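\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Frac}{\mathrm{Frac}}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\Dpst}{D_{\mathrm{pst}}}
\newcommand{\Bcrys}{B_{\mathrm{crys}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\upi}{\underline{\pi}}
\newcommand{\uep}{\underline{\varepsilon}}

\begin{document}

\title[Ramification correspondence of de Rham representations]{Ramification correspondence of de Rham representations and their torsion quotients}
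\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a complete discrete valuation field of mixed characteristic $(0,p)$ with perfect residue field and absolute ramification index $e$. We prove an effective form of the $p$-adic monodromy theorem, uniform in the dimension and in the Hodge-Tate weights: a de Rham representation of $G_K$ which is trivial modulo $p^n(\zeta_p-1)$, $n\geq 1$, becomes semi-stable over an extension whose upper ramification breaks are at most $e/(p^{n-1}(p-1))$. This bound is attained for all $p$ and $n$. As an application, for $p>2$ the greatest ramification breaks of the $p$-torsion and the $\ell$-torsion of an abelian variety over $K$ differ by at most $pe/(p-1)$, whatever its dimension.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Fix a prime $p$ and a perfect field $k$ of characteristic $p$. Put $K_0=\Frac(W(k))$ and let $K/K_0$ be a totally ramified extension of finite degree $e=e_K$. We write $G_K^j$ for the upper ramification subgroups of the absolute Galois group $G_K$, numbered as in \cite{Se}. For a module $M$ on which the inertia subgroup acts through a finite quotient, its greatest break is
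\[
\beta_K(M)=\inf\{j>0\mid G_K^j\text{ acts trivially on }M\}.
\]
We define $\beta(L/K)$ for a finite Galois extension $L/K$ in the same way. These numbers vanish exactly in the tame case.

Let $E/\bQ_p$ be a finite extension, $V$ be a finite-dimensional continuous $E$-representation of $G_K$ and $T$ be a $G_K$-stable $\cO_E$-lattice in $V$. Two kinds of finite inertia actions are attached to $T$. The first is the action on the quotients $T/p^nT$. The second is the action on Fontaine's module $\Dpst(V)$, which defines the conductor of $V$. When $V$ is de Rham, the $p$-adic monodromy theorem of Berger, Andr\'e, Kedlaya and Mebkhout (see \cite{Be}) says that $V$ becomes semi-stable over a finite Galois extension $L/K$. Then $\beta_K(\Dpst(V))$ is the least possible value of $\beta(L/K)$.

Much is known about bounding the first action in terms of the second. Fontaine (\cite{Fo1}) bounded the ramification of finite flat group schemes over $\cO_K$. His bound was extended to torsion crystalline and semi-stable representations by Abrashkin, Hattori, Caruso-Liu and \v{C}oupek, among others (\cite{Ab}, \cite{Ha1}, \cite{CL}, \cite{Co}). Hattori (\cite{Ha2}) showed moreover that, for $p>2$, the ramification of a finite flat group scheme killed by $p$ can be computed in equal characteristic, through the field of norms of a Kummer tower.

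This paper concerns the converse: does $T/p^nT$ control the field over which $V$ becomes semi-stable? For $\ell$-adic representations with $\ell\neq p$, wild inertia is seen faithfully modulo $\ell$. This underlies Raynaud's criterion that an abelian variety $A$ is semi-stable over $K(A[\ell])$ for odd $\ell\neq p$ (\cite{SGA7}). For $\ell=p$ the criterion fails, and the monodromy can remain wild over $K(A[p])$. We show that its breaks are nevertheless bounded by a universal multiple of the ramification index.

Normalize $v_p$ by $v_p(p)=1$. For a real number $a>1/(p-1)$, let $n\geq1$ be the integer with $n-1<a-1/(p-1)\leq n$ and put
\[
c(a)=\frac{1}{(a-n+1)\,p^{n-2}(p-1)^2}.
\]
For instance, $c(n+1/(p-1))=1/(p^{n-1}(p-1))$, and $c(1)=p/(p-1)^2$ if $p>2$.

\begin{thm}\label{main}
Let $\fa$ be a non-zero ideal of $\cO_E$ with $a=v_p(\fa)>1/(p-1)$. If the wild inertia subgroup of $G_K$ acts trivially on $T/\fa T$, then
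\[
\beta_K(\Dpst(V))\leq e\,c(a).
\]
For every $p$ and every $n\geq1$, equality holds with $a=n+1/(p-1)$ for some $K$ and some de Rham representation $V$.
\end{thm}

There is no condition on $p$, $e$, $E$, the dimension or the Hodge-Tate weights. The theorem also applies to an arbitrary lattice after passing to a splitting field. For a finite Galois extension $K'/K$, let
\[
d(K'/K)=v_K(\mathfrak{D}_{K'/K})-1+1/e(K'/K)
\]
be its logarithmic different, where $v_K(K^\times)=\bZ$. It is at most $\beta(K'/K)$.

\begin{cor}\label{general}
For any $V$ and $T$, we have
\begin{align*}
\beta_K(\Dpst(V))&\leq d(K(T/p^2T)/K)+\frac{e}{p-1},\\
\beta_K(\Dpst(V))&\leq d(K(T/pT)/K)+\frac{pe}{(p-1)^2}\qquad(p>2).
\end{align*}
The constant in the first inequality is optimal for every $p$.
\end{cor}

Together with the known bounds in the other direction, this yields the following correspondence of ramification.

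\begin{cor}\label{abelian}
Let $p>2$, let $A$ be an abelian variety over $K$ and let $\ell\neq p$ be a prime. Then
\[
-\frac{pe}{(p-1)^2}\leq\beta_K(A[p])-\beta_K(A[\ell])\leq\frac{pe}{p-1}.
\]
\end{cor}

The new inequality is the left one. It shows that an abelian variety of dimension $g$ with tame $p$-torsion has Swan conductor at most $2gpe/(p-1)^2$. Without this hypothesis, the sharp bound of Brumer-Kramer (\cite{BK}) grows like $eg\log g$. For $p=3$, elliptic curves already show that the constant on the left cannot be improved (Proposition \ref{hesse}).

The closest earlier results known to us are the following. Berger-Colmez (\cite{BC}) proved that an affinoid family of de Rham representations with bounded weights becomes semi-stable over a single finite extension. Liu (\cite{Li}) showed that semi-stability of a de Rham lattice is detected on $T/p^nT$, for an $n$ depending on the dimension and the weights. Marmora (\cite{Ma}, see also \cite{Oh}) identified the irregularity of Berger's differential equation with the limit of the Swan conductors of $\Dpst(V)$ along the cyclotomic tower.

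Our proof works with the periods of $V$. Suppose that $T$ is trivial modulo $\fa$. A period of maximal size for a Gauss norm on $W(\cO_{\mathbb{C}}^\flat)$ then gives an almost invariant vector in a semi-linear representation of $G_K$ which depends only on $L/K$. We prove a theorem of Ax-Sen-Tate type which excludes such vectors when $L/K$ is too ramified. For this we move $L/K$ to equal characteristic along the Kummer tower, lift it to a differential module, and descend this module by Frobenius until its connection has large norm. The relation between breaks and radii of convergence, of which Lemma \ref{taylor} proves the case we need, is due to Crew, Matsuda and Tsuzuki (see \cite[Chapter 19]{Ke}). The use of the Kummer tower to get exact constants in the Ax-Sen-Tate theorem goes back to Le Borgne (\cite{LB}).

\section{Review of ramification, periods and differential modules}\label{review}

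In this section and the next, we assume that $k$ is algebraically closed.

\subsection{Ramification breaks}

We write $\varphi_{K'/K}$ and $\psi_{K'/K}$ for the Herbrand functions of a finite extension, so that $G_K^j\cap G_{K'}=G_{K'}^{\psi_{K'/K}(j)}$. Let $M$ be a $G_K$-module with finite image. The ratio $\beta_K(M)/e_K$ is unchanged by a tame extension of $K$. The next two lemmas describe the effect of wild extensions.

\begin{lem}\label{down}
Let $K'/K$ be a finite Galois extension and $\theta\geq1/(p-1)$. If $\beta_{K'}(M)\leq\theta e_{K'}$, then $\beta_K(M)\leq d(K'/K)+\theta e_K$.
\end{lem}
\begin{proof}
We have $\varphi_{K'/K}(x)\leq x/[K':K]+d(K'/K)$ for $x\geq0$, by \cite[IV, \S1, Proposition 4 and \S3, Lemme 3]{Se}. Thus $j>d(K'/K)+\theta e_K$ implies $\psi_{K'/K}(j)>\theta e_{K'}$. The lower ramification subgroups of $\Gal(K'/K)$ of index greater than $e_{K'}/(p-1)$ are trivial (\cite[IV, \S2, Exercice 3]{Se}). Hence $G_K^j=G_{K'}^{\psi_{K'/K}(j)}$, and this group acts trivially on $M$.
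\end{proof}

\begin{lem}\label{window}
Let $0<c<p/(p-1)$. If $\beta_K(M)/e_K>c$, then there is a finite extension $K'/K$ with $c<\beta_{K'}(M)/e_{K'}<p/(p-1)$.
\end{lem}
\begin{proof}
Put $\delta=p/(p-1)-c$ and $\beta=\beta_K(M)$. We may assume $\beta/e\geq p/(p-1)$. After a tame extension, there is an integer $j$ prime to $p$ with $\delta/2<j/e<\delta$. For a uniformizer $\pi$, the equation $X^p-X=\pi^{-j}$ defines a cyclic extension $K'/K$ of degree $p$ with break $j$ (\cite[IV, \S2, Exercice 5]{Se}). Since $j<\beta$, we have $\beta_{K'}(M)=j+p(\beta-j)$. So the ratio drops by $(1-1/p)j/e$, which lies between $\delta/4$ and $\delta$. We repeat this until the ratio is less than $p/(p-1)$.
\end{proof}

\subsection{The Kummer tower}

Let $\mathbb{C}$ be the completed algebraic closure of $K$ and put $R=\cO_{\mathbb{C}}^\flat$. An element $x\in R$ is a sequence $(x^{(n)})$ in $\cO_{\mathbb{C}}$ with $(x^{(n+1)})^p=x^{(n)}$, and we put $v_R(x)=v_p(x^{(0)})$. Choose $\upi=(\pi_n)\in R$ with $\pi_0$ a uniformizer of $K$, and $\uep=(1,\zeta_p,\zeta_{p^2},\ldots)\in R$ with $\zeta_p\neq1$. Put $K_\infty=\bigcup_nK(\pi_n)$ and $G_\infty=G_{K_\infty}$.

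The field of norms of $K_\infty/K$ is the subfield $\cX=k((\upi))$ of $\Frac(R)$. Its separable closure is dense in $\Frac(R)$ and has Galois group $G_\infty$ (\cite{Wi}). The first break of $K_\infty/K$ is $j_0=pe/(p-1)$. Hence, by \cite[Corollaire 3.3.6]{Wi},
\begin{equation}\label{kummer}
G_K=G_K^{j_0}G_\infty,\qquad G_\cX^j=G_K^j\cap G_\infty\quad(j\leq j_0).
\end{equation}
In particular we may fix an element
\[
\sigma\in G_K^{j_0}\quad\text{with}\quad\sigma(\upi)=\uep\,\upi.
\]

\begin{lem}\label{norms}
Let $L/K$ be a finite Galois extension with group $\Gamma$ and $\beta(L/K)<j_0$. Let $\cY/\cX$ correspond to $LK_\infty/K_\infty$. Then $\Gal(\cY/\cX)=\Gamma$ as filtered groups. For every uniformizer $z$ of $\cY$ and every $g\neq1$ in $\Gamma$, we have
\[
v_R(\sigma z-z)>v_R(gz-z).
\]
\end{lem}
\begin{proof}
The group $G_K^{j_0}$ fixes $L$, and $G_K^j=(G_K^j\cap G_\infty)G_K^{j_0}$ for $j\leq j_0$. The first assertion therefore follows from \eqref{kummer}. It gives
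\[
e_Lv_R(gz-z)\leq\psi_{L/K}(\beta(L/K))+1<\psi_{L/K}(j_0)+1.
\]
The element $z$ comes from a norm-compatible system of uniformizers $z_n$ of the fields $L_n=L(\pi_n)$. By the construction of the embedding $\cY\subset\Frac(R)$, the numbers $v_p(z^{(n)}-z_n)$ are bounded below by a positive constant (\cite[2.2.1 and 4.2.1]{Wi}). Herbrand's theorem for possibly non-Galois extensions (\cite[Appendice]{De}) gives
\[
p^ne_Lv_p(\sigma z_n-z_n)\geq\psi_{L_n/K}(j_0)+1\geq\psi_{L/K}(j_0)+1.
\]
Since $(\sigma z-z)^{(n)}\equiv\sigma z^{(n)}-z^{(n)}$ modulo $p$, taking $n$ large yields $e_Lv_R(\sigma z-z)\geq\psi_{L/K}(j_0)+1$.
\end{proof}

\subsection{Gauss valuations and periods}

Put $u=[\upi]$. For $r>0$, the ring $W(R)[1/p,1/u]$ has the $G_K$-invariant valuation
\[
w_r\Big(\sum_ip^i[x_i]\Big)=\min_i\,(i+rv_R(x_i)),
\]
and its Frobenius $\phi$ satisfies $w_r\circ\phi=w_{pr}$ (\cite[Chapitre 1]{FF}). Define
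\[
m(r)=\sum_{j\geq0}\min(1,r/p^j).
\]
This is an increasing bijection of $(0,\infty)$ onto itself. For $n\geq1$ it equals $n-1+rp^{2-n}/(p-1)$ on $[p^{n-2},p^{n-1}]$. Therefore, for $a>1/(p-1)$,
\begin{equation}\label{cm}
c(a)=\frac{1}{(p-1)\,m^{-1}(a)}<\frac{p}{p-1}.
\end{equation}

The element $\xi=([\uep]-1)/([\uep^{1/p}]-1)$ has the form $[\xi_0]+p\xi'$, with $v_R(\xi_0)=1$ and $\xi'\in W(R)^\times$. Thus $w_r([\uep]-1)=\min(1,r)+w_{r/p}([\uep]-1)$. As $w_r([\uep]-1)$ tends to $0$ with $r$, it equals $m(r)$. This holds for any choice of $\uep$, so that
\begin{equation}\label{eps}
w_r([\uep]^i-1)=m(rp^{v_p(i)})\qquad(0\neq i\in\bZ[1/p]).
\end{equation}

From now on $r$ is \emph{irrational}. The minimum defining $w_r$ is then attained by a single term, so the completion $B_r$ of $W(R)[1/p,1/u]$ is a field, with value group $\bZ+r\bQ$. Fix a field $E'$ which is a factor of $K_0\otimes_{\bQ_p}E$ and put
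\[
\cB_r=E'\otimes_{K_0}B_r,
\]
with $G_K$ acting trivially on $E'$. Since $E'/K_0$ is totally ramified, this is again a complete valued field. We write $w$ for its valuation. Let $F_\infty\subset\cB_r$ be the $E'$-span of the elements $u^i$ with $i\in\bZ[1/p]$.

The next lemma is the usual trace argument of Tate (\cite{Ta}).

\begin{lem}\label{AST}
Let $x\in\cB_r$ satisfy $w(gx-x)\geq C$ for all $g\in G_\infty$. Then for any $C'<C$ there is $x'\in F_\infty$ with $w(x-x')>C'$.
\end{lem}
\begin{proof}
The closure $\bar F_\infty$ of $F_\infty$ is a field, as each of its non-zero elements has a unique dominant monomial. It contains $W(\cO_{\cX^{\mathrm{perf}}})$. By continuity of the Teichm\"uller map, we may assume that $x$ is a finite $E'$-linear combination of Teichm\"uller lifts of elements of a finite Galois extension $\cY$ of $\cX$. Let $\mathrm{Tr}$ denote the sum over $\Gal(\cY^{\mathrm{perf}}/\cX^{\mathrm{perf}})$.

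Take $\alpha\in\cY^{\mathrm{perf}}$ of trace $1$. Replacing it by a $p$-power root, we may assume $r|v_R(\alpha)|<\min(1,C-C')$. Since $\mathrm{Tr}([\alpha])$ lies in $[\alpha]W(R)$ and is congruent to $1$ modulo $p$, it has valuation $0$. Thus $x''=\mathrm{Tr}([\alpha]x)/\mathrm{Tr}([\alpha])$ lies in $\bar F_\infty$ and satisfies $w(x''-x)\geq C+rv_R(\alpha)>C'$. Any $x'\in F_\infty$ close enough to $x''$ will do.
\end{proof}

For a finite quotient $\Gamma$ of $G_K$, let $\cW_r(\Gamma)$ be the algebra of maps $f:\Gamma\to\cB_r$. The group $G_K$ acts on it semi-linearly by $(\gamma f)(g)=\gamma(f(\gamma^{-1}g))$. We say that $\cW_r(\Gamma)$ is \emph{$\fa$-small} if it is spanned over $\cB_r$ by a finitely generated $\cO_E$-submodule $T_0$ such that $(\gamma-1)T_0\subseteq\fa T_0$ for all $\gamma\in G_K$.

\begin{lem}\label{periods}
Suppose that $G_K$ acts trivially on $T/\fa T$, and let $\Gamma$ be the image of $G_K$ in the automorphism group of $\Dpst(V)$. Then $\cW_r(\Gamma)$ is $\fa$-small for every irrational $r>0$.
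\end{lem}
\begin{proof}
We may assume $\Gamma=\Gal(L/K)\neq1$. The module $D=(\Bcrys\otimes_{\bQ_p}V)^{G_L}$ is the kernel of the monodromy operator on $\Dpst(V)$. This operator is nilpotent and commutes with $\Gamma$, so $\Gamma$ acts faithfully on $D$. The Frobenius of $D$ is bijective, commutes with $\Gamma$ and permutes the factors of $K_0\otimes_{\bQ_p}E$ transitively. Hence $\Gamma$ also acts faithfully on $D'=E'\otimes_{K_0\otimes E}D$.

Put $t=\log[\uep]$ and $B^+=\bigcap_n\phi^n(\Bcrys^+)$. For large $h$ we have $t^hD\subset\Bcrys^+\otimes V$ and $\phi(t^hD)=t^hD$, whence $D\subset B^+[1/t]\otimes V$. The ring $B^+$ is the completion of $W(R)[1/p]$ for all the Gauss valuations, and each of them extends to a valuation of $B^+$ which is finite on non-zero elements (\cite[1.10]{FF}). So $B^+[1/t]$ embeds equivariantly into $B_r$.

The map $\Bcrys\otimes_{K_0}D\to\Bcrys\otimes_{\bQ_p}V$ is injective (\cite{Fo2}). Its matrix thus has a non-zero maximal minor, which remains non-zero in $B_r$. Taking the $E'$-component, we obtain an equivariant injection
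\[
\cB_r\otimes_{E'}D'\to\cB_r\otimes_EV.
\]
By Burnside's theorem, $E'[\Gamma]$ embeds into a finite direct sum of tensor powers of the faithful representation $D'$. Let $T'$ be the corresponding sum of tensor powers of $T$. As the regular representation is self-dual, we get an equivariant surjection $\cB_r\otimes_{\cO_E}(T')^\vee\to\cW_r(\Gamma)$. The lattice $(T')^\vee$ is trivial modulo $\fa$, and we take $T_0$ to be its image.
\end{proof}

\subsection{Differential modules}

Let $F_y$ be the completion of $E'(y)$ for a Gauss valuation $w$. Let $M$ be a finite-dimensional differential module over $F_y$ for the derivation $\partial_y=d/dy$. The Taylor series of $x\in M$ is
\[
\tau_y(x)(S)=\sum_{j\geq0}\frac{y^j\partial_y^j(x)}{j!}S^j.
\]
Let $\irr(M)$ be the least $\iota\geq0$ such that all these series converge on the disc $w(S)>\iota$. In the terminology of \cite[Chapter 9]{Ke}, the intrinsic radius of $M$ is $p^{-\irr(M)}$. We use the following results of Christol, Dwork and Robba.

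\begin{prop}\label{CD}
\begin{enumerate}
\item If $\irr(M)<1/(p-1)$, then $M\simeq F_y\otimes_{F_{y^p}}M'$ for a differential module $M'$ over $F_{y^p}$ with $\irr(M')=p\cdot\irr(M)$.
\item If $\irr(M)>1/(p-1)$, then $M$ has a non-zero quotient differential module $Q$, with a valuation $w$ admitting an orthogonal basis, such that
\[
w(y\partial_yq)=w(q)-\irr(M)+1/(p-1)\qquad(q\in Q).
\]
\end{enumerate}
\end{prop}
\begin{proof}
Assertion (1) is the existence of the Frobenius antecedent (\cite{CD}, \cite[Theorem 10.4.2]{Ke}).

For (2), put $|\cdot|=p^{-w(\cdot)}$. The spectral radius of $\partial_y$ on $M$ is
\[
\lambda=|y|^{-1}p^{\irr(M)-1/(p-1)},
\]
which exceeds the operator norm $|y|^{-1}$ of $\partial_y$ on $F_y$. By the decomposition theorem \cite[Theorem 6.6.1]{Ke}, $M$ has an irreducible quotient $Q$ with the same spectral radius. Take $0\neq q_0\in Q$ and put $q_i=\partial_y^iq_0$. Then $q_0,\ldots,q_{d-1}$ is a basis, where $d=\dim Q$. Write $q_d=\sum_{i<d}P_iq_i$. By \cite[Theorems 6.4.4 and 6.5.3]{Ke} and irreducibility, we have $|P_i|\leq\lambda^{d-i}$ and $|P_0|=\lambda^d$.

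Declare the basis to be orthogonal with $|q_i|=\lambda^i$. The linear map $q_i\mapsto q_{i+1}$ multiplies all norms by $\lambda$. It differs from $\partial_y$ by an operator of norm $|y|^{-1}<\lambda$, so $|\partial_yq|=\lambda|q|$ for all $q$.
\end{proof}

\section{An Ax-Sen-Tate theorem with ramified coefficients}\label{gap}

Let $L/K$ be a finite Galois extension with group $\Gamma$ and put $b=\beta(L/K)/e$. Throughout this section we assume $0<b<p/(p-1)$ and fix an irrational number $s$ with
\[
\frac1{p-1}<sb<\frac p{p-1}.
\]
Put $\kappa=m(s)-sb+1/(p-1)$. We have $m(s)\geq\min(1,s)\,p/(p-1)$ and $m(s)-m(s/p)=\min(1,s)$. Treating the cases $s<1$ and $s>1$ separately, we find
\begin{equation}\label{ineq}
sb<m(s),\qquad m(s/p)<\kappa<m(s).
\end{equation}
Our aim is the following estimate.

\begin{thm}\label{keythm}
Let $r=s/p^n$ with $n$ sufficiently large. If $\cW_r(\Gamma)$ is $\fa$-small, then $v_p(\fa)\leq\kappa$.
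\end{thm}

\subsection{The differential module attached to $L/K$}

Let $\cY$ be as in Lemma \ref{norms} and fix a uniformizer $z$ of $\cY$. Put $N=|\Gamma|$. Write $\upi=\bar h(z)$ with $\bar h\in k[[X]]$, and lift $\bar h$ to a series $h\in X^N\cdot W(k)[[X]]^\times$. Weierstrass preparation gives
\begin{equation}\label{prep}
h(X)-u=U(u,X)f(u,X),
\end{equation}
where $U$ is a unit of $W(k)[[u,X]]$ and $f\in W(k)[[u]][X]$ is monic of degree $N$. The reduction $\bar f$ of $f$ is the minimal polynomial of $z$ over $\cX$. We choose $n$ so that $r=s/p^n$ satisfies
\[
r<1,\qquad r\,v_R(\bar f'(z))<1/2,
\]
and we write $\cB=\cB_r$ and $\cW=\cW_r(\Gamma)$.

For $g\in\Gamma$ we have $f(u,[gz])\in pW(R)$. By Hensel's lemma, $f$ has a unique root $z_g\in\cB$ with $w(z_g-[gz])>1/2$. Uniqueness gives $\gamma z_g=z_{\gamma g}$ for $\gamma\in G_\infty$. For $g\neq g'$ we have
\[
w(z_g-z_{g'})=r\,v_R(gz-g'z)<1/2.
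\]
Let $\nu$ be the maximum of these numbers. Lemma \ref{norms}, applied to the uniformizer $gz$, shows
\begin{equation}\label{close}
w(\sigma z_g-z_g)>\nu.
\end{equation}

Identify $F_u$ with the closure of $E'(u)$ in $\cB$. The \'etale $F_u$-algebra $M=F_u[X]/(f)$ is a differential module for the unique extension of $\partial_u$. The map $X\mapsto(z_g)_{g\in\Gamma}$ gives an isomorphism
\[
\cB\otimes_{F_u}M\simeq\cW,
\]
under which $G_\infty$ fixes $M$ pointwise. Put $\mu_0=[\uep]-1$. By \eqref{eps}, we have $w(\mu_0)=rp/(p-1)>rb$.

\begin{lem}\label{taylor}
We have $\irr(M)=rb$, and $\sigma x=\tau_u(x)(\mu_0)$ in $\cW$ for all $x\in M$.
\end{lem}
\begin{proof}
By \eqref{prep}, the series $H_g(Y)=u^{-1}h(z_g+Y)-1$ is the product of $u^{-1}\prod_{g'}(Y+z_g-z_{g'})$ and a unit of $\cO_\cB[[Y]]$. Let $Y_g(S)$ be its inverse for composition. Then $z_g+Y_g(S)$ is the unique formal root of $f(u(1+S),X)$ with constant term $z_g$. The map $\tau_u$ is a ring homomorphism taking $u$ to $u(1+S)$. Therefore
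\[
\tau_u(X)=(z_g+Y_g(S))_{g\in\Gamma}.
\]

Put $i(g)=v_\cY(gz-z)$, where $v_\cY(z)=1$, and let $i_0$ be the maximum of $i(g)$ over $g\neq1$. Since $w(u)=r/e$ and $v_R(z)=1/(eN)$, Lemma \ref{norms} gives
\[
w(H_g'(0))+\nu=\frac re\Big(\frac1N\sum_{g'\in\Gamma}\min(i(g'),i_0)-1\Big)=\frac re\,\varphi_{\cY/\cX}(i_0-1)=rb.
\]
Take $\lambda\in\cB$ with $w(\lambda)=\nu$. The series $H_g(\lambda Y)/(\lambda H_g'(0))$ has integral coefficients and linear term $Y$. Its reduction is a polynomial of degree at least two. Its inverse series thus has integral coefficients. Infinitely many of them are units, because a polynomial of degree at least two has no polynomial inverse.

It follows that $H_g$ and $Y_g$ are mutually inverse bijections between the discs $w(Y)>\nu$ and $w(S)>rb$, and that $Y_g$ converges on no larger disc. The element $X$ generates $M$ over $F_u$, and the Taylor series of elements of $F_u$ converge for $w(S)>0$. Hence $\irr(M)=rb$.

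Both sides of the asserted formula for $\sigma$ are ring homomorphisms $M\to\cW$. They agree on $F_u$, as $\sigma u=(1+\mu_0)u$. From $h(\sigma z_g)=\sigma u$ we get $H_g(\sigma z_g-z_g)=\mu_0$, and then \eqref{close} gives $\sigma z_g=z_g+Y_g(\mu_0)$. Since $\sigma$ has trivial image in $\Gamma$, the two homomorphisms also agree on $X$.
\end{proof}

\subsection{Almost invariant vectors}

Put $y=u^{p^n}$ and $\mu=[\uep]^{p^n}-1$, so that $w(y)=s/e$ and $w(\mu)=m(s)$. Since $sb/p<1/(p-1)$, we can apply Proposition \ref{CD} (1) $n$ times. This gives a differential module $M_n\subset M$ over $F_y$ with
\[
\cB\otimes_{F_y}M_n=\cW,\qquad\irr(M_n)=sb.
\]

For $x\in M_n$, the chain rule gives $\tau_u(x)(S)=\tau_y(x)((1+S)^{p^n}-1)$. For $1\leq i\leq p^n$ with $v_p(i)=n-j$, we have
\[
w\Big(\binom{p^n}{i}\mu_0^i\Big)\geq j+\frac{sp^{1-j}}{p-1}\geq m(s)>sb.
\]
So the composite series may be evaluated at $S=\mu_0$, and Lemma \ref{taylor} yields
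\begin{equation}\label{action}
\sigma x=\tau_y(x)(\mu)\qquad(x\in M_n).
\end{equation}

Let $Q$ be a quotient of $M_n$ as in Proposition \ref{CD} (2). Put $\cW'=\cB\otimes_{F_y}Q$ and extend the valuation of $Q$ to $\cW'$ by means of its orthogonal basis. By \eqref{action}, the actions of $G_\infty$ and $\sigma$ on $\cW$ pass to the quotient $\cW'$.

For $0\neq q\in Q$, the $j$-th term of $\tau_y(q)(\mu)$ has valuation $w(q)+j\kappa-v_p(j!)$. We have $v_p(j!)\leq(j-1)/(p-1)$ for $j\geq 1$, and $\kappa>1/(p-1)$ by \eqref{ineq}. Hence
\begin{equation}\label{lead}
w(\sigma q-q-\mu y\partial_yq)>w(\mu y\partial_yq)=w(q)+\kappa.
\end{equation}
In particular, $\sigma$ preserves the valuation of $\cW'$.

\begin{lem}\label{move}
If $x\in\cW'$ is non-zero and its coordinates lie in $F_\infty$, then $w(\sigma x-x)\leq w(x)+\kappa$.
\end{lem}
\begin{proof}
Write $x=\sum_{i\in I}y^ix_i$, where $I$ is a finite subset of $\bZ[1/p]\cap[0,1)$ and $0\neq x_i\in Q$. Let $p^{l(i)}$ be the denominator of $i$, with $l(0)=0$. For $i\in I$, put
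\[
t_i=\begin{cases}\mu y\partial_yx_0&(i=0),\\([\uep]^{p^ni}-1)\,y^ix_i&(i\neq0).\end{cases}
\]
For $i\neq0$, we have $w([\uep]^{p^ni}-1)=m(s/p^{l(i)})<\kappa$ by \eqref{eps} and \eqref{ineq}. Together with \eqref{lead}, this shows that for every $i\in I$
\[
w(t_i)\leq w(y^ix_i)+\kappa,\qquad w\big((\sigma-1)(y^ix_i)-t_i\big)>w(t_i).
\]
It therefore suffices to prove that $w(\sum_it_i)=\min_iw(t_i)$. We check that, in each fixed coordinate, the non-zero entries of the $t_i$ have pairwise distinct valuations.

The valuation of such an entry lies in
\[
m(s/p^{l(i)})+is/e+\bQ+(s/e)\bZ.
\]
Let $J$ be the least non-negative integer with $p^J>s$. Then $m(s/p^l)\in\bZ+s\theta_l$, where $\theta_l=p^{1-\max(l,J)}/(p-1)$. Suppose that two indices $i\neq i'$ give the same valuation, with $l=l(i)\geq l'=l(i')$. As $s$ is irrational, we get
\[
i-i'+e(\theta_l-\theta_{l'})\in\bZ.
\]
This is impossible if $l=l'$. If $l>l'$, then $v_p(i-i')=-l<0$, whereas $\theta_l-\theta_{l'}$ is either zero or of $p$-adic valuation $1-l$. So it is impossible in this case too.
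\end{proof}

\begin{proof}[Proof of Theorem \ref{keythm}]
Suppose $a=v_p(\fa)>\kappa$ and let $T_0\subset\cW$ be as in the definition of $\fa$-smallness. Its image in $\cW'$ is a non-zero finitely generated $\cO_E$-module. Choose an element $x$ of minimal valuation in this image. Then
\[
w(\gamma x-x)\geq w(x)+a\qquad(\gamma\in G_\infty\cup\{\sigma\}).
\]
The group $G_\infty$ fixes the orthogonal basis of $Q$. Applying Lemma \ref{AST} to each coordinate, we find $x'\in\cW'$ with coordinates in $F_\infty$ and $w(x-x')>w(x)+\kappa$. Then $w(x')=w(x)$ and $w(\sigma x'-x')>w(x')+\kappa$, contrary to Lemma \ref{move}.
\end{proof}

\section{Comparison of ramification}\label{compar}

\subsection{Proof of the bounds}

Passing to the completed maximal unramified extension of $K$ changes neither breaks nor differents, and it only extends the scalars of $\Dpst(V)$ (\cite{Fo2}). So in this subsection we may again assume that $k$ is algebraically closed.

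\begin{proof}[Proof of the inequality of Theorem \ref{main}]
After a tame extension, $G_K$ acts trivially on $T/\fa T$. Put $b=\beta_K(\Dpst(V))/e$ and suppose $b>c(a)$. Triviality of $T/\fa T$ persists over any finite extension of $K$. By \eqref{cm} and Lemma \ref{window}, we may therefore assume $c(a)<b<p/(p-1)$.

By \eqref{cm} again, we can choose an irrational number $s$ with
\[
\frac1{(p-1)b}<s<\min\Big(m^{-1}(a),\ \frac p{(p-1)b}\Big).
\]
Let $\Gamma$ be the image of $G_K$ in the automorphism group of $\Dpst(V)$. Lemma \ref{periods} shows that $\cW_r(\Gamma)$ is $\fa$-small for all $r=s/p^n$. Then Theorem \ref{keythm} and \eqref{ineq} give $a\leq\kappa<m(s)<a$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{general}]
Apply Theorem \ref{main} over $K(T/p^2T)$ or $K(T/pT)$, and then Lemma \ref{down}. In the first case we take $\theta=1/(p-1)\geq c(2)$, and in the second $\theta=c(1)=p/(p-1)^2$.

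For optimality, suppose $\zeta_p\in K$, and put $L=K(\pi_1)$ and $T=\bZ_p[\Gal(L/K)]$. Then $K(T/p^2T)=L$, $d(L/K)=e$ and $\beta_K(\Dpst(V))=e+e/(p-1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{abelian}]
Let $L$ be the smallest extension of $K$ over which $A$ has semi-stable reduction. It is Galois over $K$, and $G_L$ is the kernel of the action on the semi-simplification of $V_\ell A$ (\cite{SGA7}). Wild inertia acts on $T_\ell A$ through a finite $p$-group. This group acts faithfully both on that semi-simplification and on $A[\ell]$. Moreover, $A$ is semi-stable over a finite extension of $K$ if and only if $V_pA$ is (\cite{CI}, \cite[5.3]{Br}). Hence
\begin{equation}\label{same}
\beta_K(A[\ell])=\beta(L/K)=\beta_K(\Dpst(V_pA)).
\end{equation}
The left inequality now follows from Corollary \ref{general}.

Over $L$, the representation $V_pA$ is semi-stable with Hodge-Tate weights in $\{0,1\}$. In our numbering, \cite[Theorem 1.1]{Ha1} then states that $\beta_L(A[p])\leq pe_L/(p-1)$. Lemma \ref{down} and the inequality $d(L/K)\leq\beta(L/K)$ give the right inequality.
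\end{proof}

A weaker congruence still bounds the monodromy.

\begin{cor}\label{small}
Suppose that wild inertia acts trivially on $T/\fa T$, where $a=v_p(\fa)>0$. Let $h\geq0$ be the least integer with $2^ha>1/(p-1)$. Then
\[
\beta_K(\Dpst(V))\leq(h+1)\frac{pe}{p-1}.
\]
\end{cor}
\begin{proof}
For $h=0$, use Theorem \ref{main} and \eqref{cm}. Let $h>0$, so that $a\leq1$. After a tame extension, $G_K$ acts trivially on $T/\fa T$. Then $K'=K(T/\fa^2T)$ is a compositum of cyclic extensions of degree $p$, whence $d(K'/K)\leq\beta(K'/K)\leq pe/(p-1)$. We conclude by induction on $h$ and Lemma \ref{down}.
\end{proof}

\subsection{Optimality}

The next proposition completes the proof of Theorem \ref{main}.

\begin{prop}\label{sharp}
Let $n\geq1$, $E=\bQ_p(\zeta_p)$ and $\fa=(p^n(\zeta_p-1))$. There exist a finite extension $K/\bQ_p$ with $e=p^{n-1}(p-1)$ and a de Rham character $V$ of $G_K$ with values in $\cO_E^\times$ such that wild inertia acts trivially modulo $\fa$ and $\beta_K(\Dpst(V))=1$.
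\end{prop}
\begin{proof}
Let $U^i$ be the higher unit groups of $E$. Put $\Delta=\Gal(E/\bQ_p)$, let $\omega$ be its Teichm\"uller character and let $\epsilon\in\bZ_p[\Delta]$ be the associated idempotent. The group $\Delta$ acts on $U^i/U^{i+1}$ by $\omega^i$. Hence $(U^1)^\epsilon=\mu_p\times(U^p)^\epsilon$, and the logarithm shows that $(U^p)^\epsilon\simeq\bZ_p$. For $x\in U^1$, write $x^\epsilon=\chi(x)\eta(x)$ accordingly. Then
\[
\chi(\zeta_p)=\zeta_p,\qquad\chi(U^2)=1,\qquad\eta(\zeta_p)=1.
\]

Extend $\chi$ and $\eta$ to $E^\times$, trivially on $\mu_{p-1}$ and on a uniformizer, and view them as characters of $G_E$ by local class field theory. Choose $\epsilon'\in\bZ[\Delta]$ congruent to $\epsilon$ modulo $p^n$. Let $\rho$ be a character of $G_E$ given by $x\mapsto x^{\epsilon'}$ on $\cO_E^\times$. Up to an unramified twist, it is a product of integral powers of conjugates of a Lubin-Tate character, so it is crystalline. Put $V=\rho\chi^{-1}$. Then inertia acts on $\Dpst(V)$ by $\chi^{-1}$. Since $(U^1)^{p^n}\subseteq1+\fa$, we have $V\equiv\eta$ modulo $\fa$ on wild inertia.

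Let $K/E$ be the extension cut out by $\eta$ modulo $\fa$. It is totally ramified of degree $p^{n-1}$, and $U^p$ surjects onto its Galois group. Thus $\psi_{K/E}(1)=1$ and $G_K^1=G_E^1\cap G_K$. This group contains a lift of $\zeta_p\in U^1$, so $\chi$ is non-trivial on it. For $j>1$, the character $\chi$ is trivial on $G_K^j$. Hence $\beta_K(\Dpst(V))=1$.
\end{proof}

One might hope that the bound $e/(p-1)$ already holds for lattices which are trivial modulo $p$. This is false, and for $p=3$ the constant $c(1)=3/4$ is the best possible.

\begin{prop}\label{hesse}
Let $p=3$, let $k$ be algebraically closed and suppose $\zeta_3\in K$. For any integer $j$ with $0<j<e/2$ and $3\nmid e+j$, there is an elliptic curve $A$ over $K$ with $A[3]\subset A(K)$ and
\[
\beta_K(\Dpst(V_3A))=\beta_K(A[2])=(e+j)/2.
\]
\end{prop}
\begin{proof}
Take $\delta\in K$ with $v_K(\delta)=j$. Let $A$ be the cubic
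\[
x_0^3+x_1^3+x_2^3=3(1+\delta)x_0x_1x_2
\]
with origin $(1:-1:0)$. Its nine flexes are rational over $K$. Its points of order two are $(1:1:1+Y)$, where
\[
Y^3+3Y^2-3\delta Y-3\delta=0.
\]
The roots of this polynomial have valuation $(e+j)/3$. So its splitting field $L$ is a cyclic cubic extension of a tame extension of $K$, of degree $d\leq2$. The derivative $3(Y^2+2Y-\delta)$ has valuation $e+j$ at a root, because $j<e/2$. Hence two distinct roots differ by an element of valuation $(e+j)/2$.

Let $g\in\Gal(L/K)$ have order three. Since $v_L(Y)$ is prime to $3$, the lower break of $g$ is $v_L(gY/Y-1)=d(e+j)/2$. Therefore $\beta(L/K)=(e+j)/2$, and we conclude by \eqref{same}.
\end{proof}

As $e$ grows, the ratio $(e+j)/(2e)$ can be made arbitrarily close to $3/4$.

\begin{rmk}
Let $V$ be de Rham of dimension $d$ over $E$. Since Swan conductors are integers, a positive break of $\Dpst(V)$ is at least $1/d$. So in Theorem \ref{main}, if $de\,c(a)<1$, then $V$ becomes semi-stable over a tame extension. For example, this holds whenever $e=1$, $d\leq p-2$ and $T/pT$ is tame, for arbitrary $E$ and arbitrary weights.
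\end{rmk}

\begin{rmk}
We have shown that $c(a)$ is optimal for $a=n+1/(p-1)$ and for $(p,a)=(3,1)$. We do not know whether it is optimal for every $a$. Our method also concerns only the greatest break. It would be interesting to compare the multiplicities of the other breaks of $\Dpst(V)$ with the ramification of $T/p^nT$, uniformly in the dimension.
\end{rmk}

\end{document}
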